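\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbf E}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\eps}{\varepsilon}
\newcommand{\st}[2]{\medskip\noindent{\bf #1}\quad{\it #2}\medskip}
\newcommand{\pf}{\noindent{\bf Proof}\quad}
\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{center}
{\Large\bf Dominant components of Hurwitz spaces\\ and their monodromy}
\vskip 0.3in
{\bf Abstract}\\[\baselineskip]
\parbox{13cm}{\quad
We consider coverings of large degree of a Riemann surface with arbitrary ramification types. An absolutely bounded number of branch points with few unramified sheets forces almost all coverings with a given lifting invariant into one irreducible component of the Hurwitz space. Over the sphere, under an unambiguity condition, the monodromy group of this component is alternating or symmetric. The theorems of Conway--Parker and Roberts--Venkatesh fix the group and let the number of branch points grow; here that number may stay fixed.}
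\end{center}

\section{Introduction}

Fix a compact connected Riemann surface $\Sigma^h$ of genus $h\ge0$. Let $G$ be $A_n$ or $S_n$, and let $C_1,\dots,C_r$ be nontrivial conjugacy classes of $G$ which generate $G$, an even number of them being odd. A $G$-covering of $\Sigma^h$ with these local monodromies at $r$ given points is the $G$-conjugacy class of a generating system of $G$ satisfying
\begin{equation}
x_1\cdots x_r\,[a_1,b_1]\cdots[a_h,b_h]=1,\qquad x_i\in C_i,
\end{equation}
where $[a,b]=aba^{-1}b^{-1}$. As the ordered branch points move, these coverings form the Hurwitz space $\mathcal H$, a finite unramified cover of the configuration space. Its irreducible components are the orbits of the pure braid group of $\Sigma^h$.

Hurwitz [H] asked for the number of coverings, and also whether the algebraic problem of finding them is irreducible and what its group is. The number is accessible through characters or degeneration. For instance, Li, Zhao and Zheng [LZZ] obtained a recursion for every $h$ when all branch points but one are simple. This paper is about the other two questions.

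Irreducibility is known when most of the branching is simple. It is due to Clebsch and Hurwitz for simple coverings of the sphere; see [Wa] for two special points, and [GHS], [Ka] for $h>0$. Fried [F] treated 3-cycles, and Kulikov [Ku] treated data in which a suitable odd class is repeated many times. The general result is the Conway--Parker theorem [FV], [Wo]: for $h=0$ and a fixed group, the lifting invariant determines the component once every class is repeated sufficiently often. In the same limit Roberts and Venkatesh [RV] proved that the monodromy group is alternating or symmetric, under suitable conditions on the classes. These results do not apply to a fixed number of branch points with arbitrary ramification and growing degree.

We recall the lifting invariant of Fried and Serre (see [F], [RV, \S4]). Let $\tilde S_n$ be a Schur double cover of $S_n$, and $\tilde G$ the preimage of $G$. Choose a class $\tilde C_i$ of $\tilde G$ over each $C_i$, and say that $C_i$ {\it splits} if $\tilde C_i\to C_i$ is bijective. If all classes split, the left side of (1.1) lifts to an element $\lambda=\pm1$, which is constant on components. Let $\mathcal H_\lambda$ be the corresponding part of $\mathcal H$. If some class does not split, put $\lambda=1$ and $\mathcal H_\lambda=\mathcal H$.

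Define the {\it weight} of a permutation $g$ with $f$ fixed points, and the total weight, by
$$
w(g)=\frac{\log\big(n/\max(f,1)\big)}{\log n}\in[0,1],\qquad W=\sum_{i=1}^r w(C_i).
$$
The following theorems are proved in Section 3.

\st{Theorem A}{There are absolute constants $c>0$, $W_0$ and $n_0$ with the following property. If $n\ge n_0$ and $W\ge W_0$, then for every $h\ge0$ each $\mathcal H_\lambda$ is nonempty and has an irreducible component of degree at least
$$(1-n^{-cW})\deg\mathcal H_\lambda .$$}

We call this component {\it dominant}.

\st{Theorem B}{In the situation of Theorem A let $h=0$. If $G=S_n$, assume that no $C_i$ is an even class with pairwise distinct cycle lengths. Let $N$ be the number of non-isomorphic $n$-sheeted coverings in a fibre of a dominant component. Then the monodromy group acting on these coverings is $A_N$ or $S_N$.}

\noindent{\bf Remark}\quad
The condition $W\ge W_0$ holds as soon as $2W_0$ of the branch points have at most $\sqrt n$ unramified sheets each, whatever their cycle types and whatever the other branch points. It also holds for every datum of total ramification at least $W_0\,n\log n$. No class has to be repeated. The extra condition in Theorem B makes the classes $\tilde C_i$ unambiguous in the sense of [RV].

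If in Theorem B we have $G=S_n$ and some class does not split, the dominant component is unique and therefore defined over $\mathbb Q$. Hilbert's irreducibility theorem then gives rational branch points over which all but a fraction $n^{-cW}$ of the coverings are Galois conjugate, with group $A_N$ or $S_N$.

We do not decide whether there are further small components, and we have not computed $W_0$.
\medskip

The proof uses powers of Dehn twists to conjugate part of a tuple by a single 3-cycle. These moves define an approximate action of a finitely presented group, which turns out to be the universal central extension of $A_n$. This is why no further invariant appears. The use of twists as a source of randomness follows Goldman [Go] and, for finite groups, Bourgain, Gamburd and Sarnak [BGS]. Taking a power of a random permutation to obtain a short cycle is a classical device, used for instance in [D]. The passage to $G\times G$ in order to prove multiple transitivity is taken from [Gi], [DT] and [RV].

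\section{Dominant braid orbits}

Throughout, $n$ is large, and $c>0$ and all implied constants are absolute. Write $S=S_n$ and $A=A_n$, with double covers $\tilde S$ and $\tilde A$. Permutations act on the left. ``Random'' means uniformly distributed.

Let $k=1$ or $2$; the second case is needed only for Theorem B. We consider tuples with entries in $\tilde S^k$, on which $S^k$ acts by conjugation. Each entry carries a label. Braids act by the moves $(x,y)\mapsto(xyx^{-1},x)$ on adjacent entries, and carry the labels along. Write $x\sim x'$ if a braid takes $x$ to $x'$. When the labels are in the same order, this braid is pure. An interval of entries may be braided as if it were one entry, equal to its product.

A {\it type} is an $A^k$-orbit in $\tilde S^k$ whose $k$ coordinates are noncentral and have the same weight. This weight lies between $n^{-2}$ and $1$. A {\it box} is a product $X=K_1\times\dots\times K_r$ of types, and its weight is the sum of their weights. A {\it fibre} of $X$ is a nonempty set consisting of all tuples in $X$ with a given product. An {\it orbit} of $X$ is a class of $\sim$ restricted to $X$. A fixed braid maps a box bijectively onto a box, and respects fibres and orbits. We use three elementary operations.

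\begin{itemize}
\item[(B1)] The full twist on an interval conjugates its entries by their product.
\item[(B2)] A subsequence can be shuffled in any way among the other entries, keeping the order of both, so that its own entries are unchanged. The others are conjugated.
\item[(B3)] An interval with central product can be conjugated by any element of the group generated by the other entries, which remain unchanged.
\end{itemize}

\noindent For (B3), note that such an interval can pass an entry either with no change at all or so as to be conjugated by that entry.

\st{Lemma 2.1}{There is an absolute constant $L_0$ such that, in a box of weight at least $L_0$, the product of a random tuple has density $1+O(1/n)$ with respect to the uniform measure on a coset of $\tilde A^k$.}

\pf We may assume $k=1$. The irreducible characters of $S$ satisfy
\begin{equation}
|\chi(g)|\le\chi(1)^{1-cw(g)},\qquad \sum_\chi\chi(1)^{-1}=O(1),
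\end{equation}
by [MS, Theorem 1] and [LS, Theorem 1.1]. We first extend (2.1) to $A$, $\tilde S$ and $\tilde A$, decreasing $c\le1$ if necessary.

For $A$, the normalized character values are those of $S$, except for the halves of a self-conjugate character at an element $g$ with distinct cycle lengths. The centralizer of such a $g$ has order at most $n^{\sqrt{2n}}$, and this bounds $|\chi(g)|^2$. A self-conjugate character has degree at least $2^{n/8}$ [MS, \S2.3]. So (2.1) holds for $A$.

A faithful irreducible character $\theta$ of $\tilde S$ or $\tilde A$ has degree $D\ge2^{(n-4)/2}$ [HH], and there are $e^{O(\sqrt n)}$ of them. This gives the second estimate. The function $|\theta|^2$ is a character of $S$ or $A$, in which an irreducible $\chi$ has multiplicity $\langle\theta,\theta\chi\rangle\le\chi(1)$. Hence the constituents of degree at most $\sqrt D$ account for a fraction $\eta=O(D^{-1/2})$ of its degree. With $s=D^{-cw(g)/4}$ we get
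$$|\theta(g)|^2/D^2\le\eta+(1-\eta)s^2\le s,$$
because $\eta/(1-\eta)\le s\le1$. This gives the first estimate.

Now let $\rho$ be an irreducible representation of $\tilde S$ of degree $d>1$, so that $d\ge n-1$. An odd type is a conjugacy class of $\tilde S$. An even type is a class of $\tilde A$, and the constituents of $\rho|_{\tilde A}$ have degree at least $d/2$. So the mean of $\rho$ over a type of weight $w$ has operator norm at most $d^{-cw/2}$. By Fourier inversion, the density differs from 1 by at most $\sum_{d>1}d^{2-cL_0/2}$, which is $O(1/n)$ for large $L_0$. $\Box$

\st{Lemma 2.2}{There is an absolute constant $t$ with the following property. Let $H$ be a product of $k$ symmetric groups of degrees between $n-3$ and $n$. Let $(a_1,b_1,\dots,a_t,b_t)\in H^{2t}$ have density $O(1)$ with respect to the uniform measure, and choose $z_j$ independently at random in $\langle(a_jb_j)^2\rangle$. If $f:H\to[-1,1]$ has mean zero on each coset of $[H,H]$, then
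$$\E_{a,b}\big|\E_z f(z_1a_1z_1^{-1}\cdots z_ta_tz_t^{-1})\big|^2=O(n^{-48}).$$}

\pf We may assume that $(a,b)$ is uniform. Then $g_j=a_jb_j$ is independent of $a_j$. Expanding the square and changing variables, the left side becomes
$$\E\,f(P)\overline{f(P')},\qquad P=a_1\cdots a_t,\quad P'=v_1a_1v_1^{-1}\cdots v_ta_tv_t^{-1}.$$
Here $v_j$ is random in $\langle g_j^2\rangle$, and all the $a_j,v_j$ are independent.

By Schur's lemma, distinct irreducible representations give no cross terms. Consider one Fourier component $f_\rho=\tr(M\rho(\cdot))$, where $\rho$ has character $\chi$ and degree $d>1$. Its mean square is $\tr(MM^*)/d$. For every matrix $B$,
$$\E_a\,\rho(a)B\rho(vav^{-1})^{-1}=d^{-1}\tr(B\rho(v))\,\rho(v)^{-1}.$$
Applying this $t$ times, we obtain
$$\E_a\,f_\rho(P)\overline{f_\rho(P')}=\frac{\tr\big(M\rho(v_1)^{-1}M^*\rho(v_t)\big)}{d}\prod_{j<t}\frac{\chi(v_{j+1}^{-1}v_j)}{d}.$$
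The first factor is at most $\tr(MM^*)/d$ in modulus. The factors with odd $j$ are independent. It therefore suffices to prove $\E|\chi(v_2^{-1}v_1)|/d\le n^{-c}$ and to take $t$ large.

Project to a factor of $H$ on which $\chi$ is nonlinear. The length of the cycle of a random permutation through a given point is uniformly distributed. So $v_j$ fixes that point with probability $O(\log n/n)$, and otherwise sends it to a random other point. Hence $v_2^{-1}v_1$ has on average at most 2 fixed points, and it has more than $\sqrt n$ with probability at most $2/\sqrt n$. Now apply (2.1). $\Box$
\medskip

Put $L=t(L_0+1)$. A {\it pattern} on an interval is the event that the first coordinate of its product maps at most six given distinct points to given distinct points.

\st{Lemma 2.3}{In a box $X$, let $m\le t$ disjoint intervals of weight at least $L$ be given, and suppose the remaining entries have weight at least $m(L+1)$. Let $E$ be an intersection of patterns, one on each interval. If $\varphi:X\to[0,1]$ is constant on orbits, then
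$$\E(\varphi\mid E)=\E\varphi+O(n^{-18}).$$}

\pf By (B2) we may assume that each interval is followed by its own reserve of weight at least $L$. The $m$ resulting units are independent, also given $E$. The function $\varphi$ depends only on their orbits and on the leftover entries. So it suffices to treat one unit.

Cut the interval and its reserve into $t$ blocks each, all of weight at least $L_0$. Interleave them, keeping the entries of the interval unchanged. The block products $a_1,b_1,\dots,a_t,b_t\in S^k$ have bounded density by Lemma 2.1, and $E$ is a condition on $a_1\cdots a_t$. Let $p\ge n^{-6}$ be the proportion of $S^k$ satisfying this condition. It is the same in each coset of $A^k$.

Even powers of the twists on the $t$ pairs of blocks preserve the box, its measure and $\varphi$. Averaging over them, we get $\E\,\varphi\cdot(1_E-p)=O(n^{-24})$ from Lemma 2.2 and the Cauchy--Schwarz inequality. Apply this to $\varphi$ and to the constant 1. $\Box$
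\medskip

Put $\eps=n^{-15}$. Fix a box $Y=Y'\times Y''$ in which each factor has weight at least $2t(L+1)$. For $y\in Y$ let $q$ be the product of its $Y'$-part. From here to Lemma 2.6, 3-cycles act in the first coordinate, and conditions on the values of a product refer to that coordinate. We identify a 3-cycle with its lift of order 3.

For each 3-cycle $\beta$ fix a triple $\mathbf i$ with $\beta=(i_1\,i_2\,i_3)$. A {\it letter} is a pair $s=(\mathbf j,\beta)$, where $\mathbf j$ is a triple of distinct points. Put
$$\alpha=(j_1\,j_2\,j_3),\qquad \pi(s)=\alpha\beta^{-1}\in\tilde A,\qquad Y_s=\{y\in Y: q(\mathbf i)=\mathbf j\}.$$
Let $y^\beta$ be the result of conjugating the $Y'$-part of $y$ by $\beta$.

Let $x$ be any tuple, with a chosen final interval of product $p$. A {\it move} $x\mapsto x^\beta$ replaces each entry $g$ of this interval by $\beta g\beta^{-1}$. Call $s$ {\it valid} for the move if $p(\mathbf j)=\beta^{\pm1}(\mathbf i)$. Every move has a valid letter. For such a letter $\alpha=p^{-1}\beta p$, so the move multiplies the product of $x$ on the right by $\pi(s)$.

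\st{Lemma 2.4}{Let $s$ be valid for $x\mapsto x^\beta$. For random $y\in Y_s$ we have $(x,y)\sim(x^\beta,y^\beta)$ with probability $1-O(\eps)$, uniformly in $x$.}

\pf Let $\varphi$ be the indicator, on $Y$, of the event that $y\in Y_s$ and the equivalence fails. Since $Y_s$ has probability at least $n^{-3}/2$, it suffices to prove $\E\varphi=O(n^{-18})$.

Braids on $Y'$ and on $Y''$ preserve $\varphi$. Take $t$ consecutive blocks at the end of $Y'$ and $t$ at the beginning of $Y''$, each of weight between $L$ and $L+1$. Call their products $a_j$ and $b_j$ respectively, and regard all products as elements of $S^k$. By Lemma 2.3, applied to $Y'$ and to $Y''$, we may condition on the event that all $a_j,b_j$ fix $i_1,i_2,i_3$. They then have bounded joint density in $H=S_{n-3}\times S^{k-1}$, a group which commutes with $\beta$.

Fix the entries outside these blocks. They decide whether $y\in Y_s$, and we may assume that this holds. Then
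$$pq=\beta^{\pm1}e\,a_1\cdots a_t$$
for a fixed $e\in H$. In $S_m$, one of the cycle types $(1,m-1)$, $(2,m-2)$ and one of the types $(1,1,m-2)$, $(1,2,m-3)$ have order prime to 3. Hence
$$D=\{g\in H: eg\text{ has order prime to }3\}$$
has density at least $(2n)^{-2}$ in each coset of $[H,H]$.

Interleave the blocks, twist the $t$ pairs, and undo the interleaving, as in Lemma 2.3. Apply Lemma 2.2 to $1_D$ minus its coset means, and use Markov's inequality. Except with probability $O(n^{-44})$, some pure braid $\theta$ of this form brings $a_1\cdots a_t$ into $D$. In $\theta(x,y)$ the element $\beta$ is then a power of $pq$. By (B1), conjugation by $\beta$ of the interval with product $pq$ is realized on $\theta(x,y)$ by a braid.

Finally, $\theta$ conjugates each block by a word in the $a_j,b_j$. These words commute with $\beta$, and they are the same for $(x,y)$ and $(x^\beta,y^\beta)$. So the tuple just obtained is $\theta(x^\beta,y^\beta)$, and $(x,y)\sim(x^\beta,y^\beta)$. $\Box$
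\medskip

We now replace the moves by exact isometries. Divide $[0,1)$ into intervals, one for each orbit of $Y$, with lengths equal to the probabilities of the orbits. Let $o(\omega)$ be the orbit attached to $\omega$. For a tuple $x$, let $F_x(\omega)$ be the equivalence class of $(x,y)$ with $y\in o(\omega)$. Equivalent tuples $x$ give the same function. For two such step functions, let $d(F,F')$ be the measure of the set where they differ.

For random $y\in Y_s$, the tuple $y^\beta$ is random subject to the pattern $q(\beta\mathbf i)=\beta\mathbf j$. By Lemma 2.3, the orbits of $y$ and of $y^\beta$ are each distributed within $O(\eps)$ of the law of $o(\omega)$, in total variation. Change their joint law by $O(\eps)$ so that both marginals are exactly this law. The new joint law is that of $(o(\psi_s\omega),o(\omega))$ for some interval exchange $\psi_s$. Setting $Fs=F\circ\psi_s$, we get a right action by isometries of the free group on the letters. Lemma 2.4 says that
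\begin{equation}
d(F_x\,s,\;F_{x^\beta})=O(\eps)\qquad\text{whenever $s$ is valid for $x\mapsto x^\beta$.}
\end{equation}

Extend $\pi$ to a homomorphism on this free group. Fix an entry $z$ and a box $X$ of weight at least $4(L+1)$. For a word $u$ put
$$\|u\|=\E_{x\in X}\;d\big(F_{(z,x)}\,u,\;F_{(z,x)}\big).$$

\st{Lemma 2.5}{If $u$ has length $\ell$ and $\pi(u)=1$, then $\|u\|=O(\ell^3\eps)$, uniformly in $z$. Every $g\in\tilde A$ equals $\pi(u_g)$ for a word $u_g$ of length $O(n)$.}

\pf {\bf Step 1.} Since the action is isometric, $\|uu'\|\le\|u\|+\|u'\|$ and $\|u^{-1}\|=\|u\|$. We claim that for every letter $s$,
\begin{equation}
\|sus^{-1}\|=\|u\|+O(\eps).
\end{equation}
Let $U,V$ be the last two blocks of $X$, in this order, each of weight between $L$ and $L+1$. Call their products $a$ and $b$. The left side of (2.3) is $\E\,d(F_{(z,x)}su,F_{(z,x)}s)$. By Lemma 2.3 we may condition on $b(\mathbf j)=\beta\mathbf i$. By (2.2) we may then replace $F_{(z,x)}s$ by $F_{(z,x^\beta)}$, the move being made on $V$. The tuple $x^\beta$ is random subject to another pattern, which Lemma 2.3 removes. This proves (2.3).

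{\bf Step 2.} Suppose that two sequences of boundedly many moves, with braids in between, have the same result for all $x$ satisfying given patterns on $U$ and $V$. Suppose also that the patterns determine valid letters for all these moves, forming words $u$ and $u'$. Then $\|uu'^{-1}\|=O(\eps)$, by (2.2) and Lemma 2.3. We obtain three families of relations $u=u'$ in this way.

If $b(\mathbf j)=\beta\mathbf i$, both $(\mathbf j,\beta)$ and $(\alpha\mathbf j,\beta)$ are valid for the move by $\beta$ on $V$. The first family identifies these two letters. Modulo this family a letter depends only on $\alpha$ and $\beta$, and we write it $\langle\alpha,\beta\rangle$. Put ${}^g\langle\alpha,\beta\rangle=\langle g\alpha g^{-1},g\beta g^{-1}\rangle$. The other two families are, for all 3-cycles $\alpha,\beta,\gamma,\delta$,
\begin{gather}
s\,\langle\pi(s)^{-1}\alpha\,\pi(s),\,\beta\rangle=\langle\alpha,\beta\rangle\;{}^\beta s,\qquad s=\langle\delta,\gamma\rangle,\\
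\langle\alpha,\delta\rangle\langle\delta,\beta\rangle=\langle\alpha,\beta\rangle.
\end{gather}
In both cases we prescribe $b$ on the supports of $\alpha$ and $\delta$, and $a$ on three points, so that $(ab)^{-1}\beta(ab)=\alpha$.

For (2.4) require $b^{-1}\gamma b=\delta$. Moving $V$ by $\gamma$ and then $UV$ by $\beta$ has the same result as moving $UV$ by $\beta$ and then $V$ by $\beta\gamma\beta^{-1}$.

For (2.5) require $b^{-1}\beta b=\delta$. Braid $(U,V)$ to $(V,b^{-1}Ub)$, move the last block by $\delta$, and braid back. This conjugates $U$ alone by $\beta$, and its letter is $\langle\alpha,\delta\rangle$. Then move $V$ by $\beta$. The result is the move by $\beta$ on $UV$.

{\bf Step 3.} Let $\Gamma_m$ be the group generated by the letters on a set of $m\ge15$ points, subject to these relations. We claim that $\pi:\Gamma_m\to\tilde A_m$ is an isomorphism. Its image is normal and noncentral, so it is onto.

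If $\delta$ is disjoint from both cycles of a letter $s$, then (2.4) gives $\langle\delta,\beta\rangle^{-1}s\,\langle\delta,\beta\rangle={}^\beta s$. Given $s$ and any letter $s'=\langle\alpha,\beta\rangle$, choose $\delta$ disjoint from all four cycles. By (2.5), $s'=\langle\delta,\alpha\rangle^{-1}\langle\delta,\beta\rangle$. Hence
$$s'^{-1}s\,s'={}^{\pi(s')^{-1}}s .$$
Thus the kernel of $\Gamma_m\to A_m$ is central, and letters in the same $A_m$-orbit are conjugate.

For pairwise disjoint $\alpha,\delta,\beta$, the three letters in (2.5) are conjugate, so they vanish in the abelianization. Every letter is a product of two such letters, again by (2.5). So $\Gamma_m$ is a perfect central extension of $A_m$ which maps onto $\tilde A_m$. By Schur's theorem $\tilde A_m$ is the universal central extension for $m\ge8$, and the claim follows.

A word of bounded length involves boundedly many points. Up to renaming the points there are only finitely many such words and presentations. If its image under $\pi$ is trivial, it is therefore a product of boundedly many conjugates of relators by words of bounded length, and its norm is $O(\eps)$. Consequently, by (2.3), if in a word of length $O(\ell)$ we replace a bounded subword by a bounded word with the same image, the norm changes by $O(\ell\eps)$.

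{\bf Step 4.} Let $\mathcal B\subset\tilde A$ consist of the lifts of products of two transpositions. By Step 3 each element of $\mathcal B$ is represented by a word of bounded length. Every element of $\tilde A$ is a product of at most $n$ elements of $\mathcal B$, which gives the words $u_g$.

With $\ell$ replacements, write $u$ as a product of $2\ell$ elements of $\mathcal B$. This gives a string of $4\ell$ transpositions with trivial product. Choose a point $i$ occurring in the string, and push its first occurrence to the right by the identities
$$(ij)(lm)=(lm)(ij),\qquad (ij)(jl)=(jl)(il),\qquad (ij)(il)=(jl)(ij).$$
The point $i$ cannot occur in the last factor alone. So after $O(\ell)$ steps two adjacent transpositions are equal, and we cancel them. Each step replaces at most two adjacent elements of $\mathcal B$, and we choose signs so as to preserve their product. A cancellation merges two elements into one. After $O(\ell^2)$ replacements a single element remains, and it equals 1. Hence $\|u\|=O(\ell^3\eps)$. $\Box$

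\st{Lemma 2.6}{Let $X$ and $Y$ be as above, with $X$ having at most $n^3$ entries. Let $z$ be any element of a type $K$. Take $(x,y)\in X\times Y$ at random, and then take $\xi'$ at random in the fibre of $K\times X$ containing $\xi=(z,x)$. Then $(\xi,y)\sim(\xi',y)$ with probability $1-O(n^{-2})$.}

\pf We first resample only the first coordinate. Let $P(\xi)$ be the first coordinate of the product of $\xi$. Let $e$ be an independent random element of the coset of $\tilde A$ containing these products, and put
$$\Phi(\xi)=F_\xi\,u_g,\qquad g=P(\xi)^{-1}e.$$
Note that $g$ is independent of $\xi$. Fix $\beta$ and a final interval, and let $s$ be a valid letter for the move $\xi\mapsto\xi^\beta$. By (2.2),
$$d\big(\Phi(\xi^\beta),\Phi(\xi)\big)\le O(\eps)+d\big(F_\xi\,s\,u_{\pi(s)^{-1}g}\,u_g^{-1},\;F_\xi\big).$$
The letter $s$ depends on $\xi$, so we bound the last term by its sum over all $O(n^6)$ letters. By Lemma 2.5 the expectation is $O(n^9\eps)$.

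Obtain $\xi^\circ$ from $\xi$ by conjugating the first coordinates of the entries by independent random elements of $A$. Once these elements are fixed, this is a fixed sequence of $O(n^4)$ moves. At each stage the first entry is fixed and the rest is random in $X$. Therefore
\begin{equation}
\E\,d\big(\Phi(\xi),\Phi(\xi^\circ)\big)=O(n^{13}\eps)=O(n^{-2}).
\end{equation}
The first coordinate of $\xi^\circ$ is uniform and independent of $\xi$ and $e$. The first coordinate of $\xi'$ has bounded density, by Lemma 2.1. As (2.6) is uniform in $z$, it also holds with $\xi'$ in place of $\xi$. Since $P(\xi)=P(\xi')$, we get
$$\E\,d(F_\xi,F_{\xi'})=\E\,d\big(\Phi(\xi),\Phi(\xi')\big)=O(n^{-2}).$$
The left side is the probability that $(\xi,y)\not\sim(\xi',y)$. If $k=2$, repeat the argument for the second coordinate, using the same density bound. $\Box$
\medskip

Put $M=5t(L+1)$ and $W_1=5(M+1)$. A box of weight at least $M$ can serve as $X$ or as $Y$. Call a tuple of weight at least $W_1$ {\it dominant} if its orbit contains more than half of its fibre. All braids preserve this property.

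\st{Lemma 2.7}{Consider a box of weight $W\ge W_1$.

(a) In each fibre, the proportion of tuples which are not dominant is $O(n^{-2})$, and also at most $n^{-cW}$.

(b) A tuple which has a dominant subsequence is dominant.

(c) If $k=1$, the image in $S$ of a dominant tuple generates a group containing $A$.}

\pf {\bf Step 1.} Suppose $W\le W_1+2$, so that there are at most $n^3$ entries. Write the box as $X_1\times\dots\times X_5$, with factors of weight at least $M$. For a random tuple $x$ in a fibre, any four of its five parts have joint density $1+O(1/n)$, by Lemma 2.1.

Resample parts $1,2,3$, keeping their product. Then resample parts $3,4,5$, keeping their product, and call the result $x''$. Lemma 2.6 applies to the first operation with $Y=X_4$. It applies to the second with $Y=X_2$, after reversing the order and inverting the entries. So $x\sim x''$ with probability $1-O(n^{-2})$.

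Given $x$, parts $1,2$ of $x''$ have density $1+O(1/n)$, and the other parts are conditionally uniform. Hence $x''$ has density at least $1/2$ on the fibre. So two independent tuples of the fibre are equivalent with probability $1-O(n^{-2})$, and the largest orbit has at least this density.

{\bf Step 2.} Let $E$ be a box of weight between $W_1$ and $W_1+1$, and let $z$ be any element of a type $K$. Take $e$ at random in a fibre of $E$, and resample $z$ together with parts $1,2,3$ of $e$. The result has bounded density on a fibre of $K\times E$. By Step 1 and Lemma 2.6, with probability $1-O(n^{-2})$ the result is dominant, it is equivalent to $(z,e)$, and $e$ is dominant.

So $(z,e)$ is dominant for one dominant $e$ in the fibre, and therefore for all of them. Thus, in the presence of a dominant $e$, a braid replaces $z$ by {\it any} element of $K$ and $e$ by another dominant tuple.

{\bf Step 3.} Write an arbitrary box as $Z\times E$, where $E$ is the shortest final interval of weight at least $W_1$. An entry in $Z$ can be shuffled next to $E$, replaced by Step 2, and shuffled back, with the other entries in $Z$ unchanged. Hence all tuples of a fibre whose $E$-part is dominant are equivalent. They have density $1-O(n^{-2})$ by Step 1, which proves the first bound in (a).

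For (b), shuffle the subsequence to the right end without changing it. By what was just proved, a braid on the subsequence makes its $E$-part dominant. The whole tuple is then dominant.

The box contains $m\ge W/(2W_1+2)$ disjoint intervals of weight at least $W_1$. Given their products and the other entries, they are independent and random in their fibres. Each fails to be dominant with probability at most $1/n$. By (b), the whole tuple fails with probability at most $n^{-m}$, which completes (a).

Finally, two random permutations generate a group containing $A$ with probability tending to 1 [D]. By Lemma 2.1 the same holds for the products of two blocks of a random tuple in a fibre. Braids preserve the group generated, so (c) follows. $\Box$

\section{Dominant braid orbits over $\Sigma^h$}

Take $W_0=10W_1$ and $k=1$. Let $\mathcal N$ be the set of systems with $x_i\in\tilde C_i$ and $a_j,b_j\in G$ such that
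$$x_1\cdots x_r\,[a_1,b_1]\cdots[a_h,b_h]=\lambda,$$
where the commutators are lifted canonically to $\tilde G$. It maps, with fibres of equal size, onto the set of solutions of (1.1) with invariant $\lambda$, or onto all solutions if some class does not split. At this stage the solutions need not generate $G$.

Fixing the $a_j,b_j$ and the types of the $x_i$ partitions $\mathcal N$ into fibres of boxes. They are nonempty by Lemma 2.1. Let $\mathcal D\subset\mathcal N$ be the set on which $x=(x_1,\dots,x_r)$ is dominant. The pure braid group of $\Sigma^h$ minus a disc acts on $\mathcal N$.

\st{Lemma 3.1}{The set $\mathcal D$ is contained in one orbit of this group.}

\pf We first change the types. The class $\tilde C_i$ is a single type unless $G=S$ and $C_i$ is even, in which case it may consist of two. In that case some entry is odd. Shuffle it next to $x_i$, twist the pair, and shuffle it back. This conjugates $x_i$ by an odd element and changes no other type. Like every braid, it preserves dominance.

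Next we change $(a,b)=(a_j,b_j)$. Let $g$ be the product of a final interval of $x$. We use the identities
\begin{equation}
g\,[a,b]=[ga,b]\;bgb^{-1},\qquad [a,b]\,g=aga^{-1}\,[a,g^{-1}b].
\end{equation}
Carry the interval past the preceding commutators by conjugating it, apply one of these identities, and carry it back in the same way. This is an automorphism of the free group on the $x_i,a_j,b_j$. It conjugates the interval, multiplies $a$ or $b$ on the left by a conjugate of $g^{\pm1}$, and fixes the other generators and the boundary word. It becomes the identity when the $x_i$ are killed. By the Dehn--Nielsen--Baer theorem and the Birman exact sequence [FM], it is induced by a pure surface braid; compare [Ka].

Choose the interval of weight between $L_0$ and $L_0+1$. By Lemmas 2.1 and 2.7(b), within the dominant orbit we can make $g$ any element of its coset while the remaining entries form a dominant tuple. The substitution leaves those entries unchanged, so $x$ remains dominant. Thus $a$ or $b$ can be multiplied by any element of a coset of $A$. If $G=S$, the same argument with one odd entry, shuffled to the end and back, provides an odd multiplier. These multipliers generate $G$.

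Hence all the fibres are joined through dominant tuples, and the dominant tuples of one fibre are equivalent. $\Box$
\medskip

\noindent{\bf Proof of Theorem A}\quad
By Lemma 2.7(a), $|\mathcal D|\ge(1-n^{-cW})|\mathcal N|$. By Lemma 2.7(c), and because the $C_i$ generate $G$, every system in $\mathcal D$ generates $G$. By Lemma 3.1 the corresponding coverings lie in one component. As $G$ acts freely by conjugation on generating systems, this component has the stated degree. $\Box$
\medskip

Now assume the hypotheses of Theorem B. Then each $\tilde C_i$ is a single type. To see this when $G=S$, let $g$ be even with a repeated cycle length. Some odd permutation commutes with $g$. If all cycles of $g$ have odd length, this permutation fixes the lift of odd order. Otherwise the two lifts of $g$ are already conjugate in $\tilde A$, by Schur's description of the classes [HH, Ch.~3].

So $\mathcal N$ is one fibre of one box, and $\mathcal D$ is an orbit of the pure braid group. We regard a pair of tuples as one tuple with $k=2$.

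\st{Lemma 3.2}{If the images of $x,x'\in\mathcal D$ in $S^r$ are not conjugate under $S$, then the pair $(x,x')$ is dominant.}

\pf We may apply any braid to the pair.

{\bf Step 1.} Cut the indices into three intervals $R_1,R_2,R_3$ of weight at least $3W_1$. A random element of the finite image of the pure braid group makes each of $x,x'$ uniform in $\mathcal D$. By Lemma 2.7(a) we may therefore assume that all six restrictions of $x,x'$ to the $R_i$ are dominant.

By Goursat's lemma, a subgroup of $S\times S$ whose projections contain $A$ either contains $A\times A$ or lies in the graph of a conjugation. If the second case held for the groups generated on all three unions $R_i\cup R_j$, the conjugating elements would agree, since $A$ has trivial centralizer. Then $x$ and $x'$ would be conjugate. The total product is central, so (B1) and (B2) allow us to rotate the intervals cyclically. We may thus assume that the entries in $R_2\cup R_3$ generate a group containing $A\times A$.

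{\bf Step 2.} We produce, without changing $R_2$ or $R_3$, an interval $B$ whose product is central in the first coordinate and noncentral in the second.

Choose in $R_1$ an index $l$ and two further disjoint sets $B_1,B_2$, each of weight between $L_0$ and $L_0+2$, whose products have the parity of $x_l$. To do so, take $x_l$ even if possible, start with sets of weight between $L_0+1$ and $L_0+2$, and discard an odd entry where necessary. Braid within $R_1$ so that it ends with $B_1,l,B_2$. By Lemmas 2.1 and 2.7(b), a further braid within $R_1$ makes the first coordinates of the products over $B_1\cup\{l\}$ and over $\{l\}\cup B_2$ central.

If the second coordinate of the product over $B_1\cup\{l\}$ is noncentral, take this interval for $B$. Otherwise (B3) allows us to conjugate it by $(1,\sigma)$, for any $\sigma\in A$. Since $x'_l$ is noncentral, some $\sigma$ makes $B=\{l\}\cup B_2$ suitable.

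{\bf Step 3.} By Lemma 2.7(a) for $k=1$ and $k=2$, there is a dominant pair $(y,y')$ on $R_3$ such that $y$ is dominant and has the same product as $x|R_3$. By a braid within $R_3$ we may assume $x|R_3=y$. We shall change $x'|R_3$ into $y'$ while keeping $y$.

Shuffle $B$ to the position between $R_2$ and $R_3$, keeping the other entries. Regard $B$ as one entry, and let $g$ be its second coordinate. Lemma 2.7(b), applied to the second coordinate, gives a braid on $R_2\cup B$ which replaces $g$ by any element of its type and keeps $x'|R_2$ dominant. After this, shuffle $B$ up to a chosen entry of $R_3$, twist the two, and shuffle $B$ back.

The first coordinate of $B$ is central, so the first coordinate of the chosen entry is unchanged. Its second coordinate is conjugated by an element that we can choose freely in a certain type. The other entries in $R_3$ are unchanged. The operation can be repeated, and the successive types depend only on parities, not on our choices. By Lemma 2.1, a large even number of repetitions conjugates the second coordinate by any prescribed element of $A$.

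Doing this for each entry, we reach $(y,y')$ on $R_3$. Lemma 2.7(b) for $k=2$ shows that the whole pair is dominant. $\Box$
\medskip

\noindent{\bf Proof of Theorem B}\quad
The $N$ coverings form the set $\Omega$ of $S$-conjugacy classes of the images of tuples in $\mathcal D$. The pairs in Lemma 3.2 all lie in one fibre, so they form one orbit. Hence the pure braid group is doubly transitive on $\Omega$.

Choose a prime $p$ with $n/2<p\le n-2$, and let $T$ be the full twist on $R_1$ raised to the power $n!/p$. It fixes a tuple unless the product over $R_1$ has a $p$-cycle. By Lemma 2.1 this happens for a proportion $(1+o(1))/p$ of $\mathcal N$. The map $\mathcal D\to\Omega$ has fibres of equal size, so $T$ moves $O(N/n)$ points of $\Omega$.

By Lemma 2.7(a), some tuple has such a $p$-cycle and is dominant on both $R_1$ and $R_2$. The twist $T$ conjugates its $R_1$-part by a $p$-cycle and fixes its $R_2$-part. Both parts generate groups containing $A$, so $T$ moves the corresponding point of $\Omega$.

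By Bochert's theorem [DM, Theorem 5.4A], in a doubly transitive group of degree $N$ not containing $A_N$, every nonidentity element moves at least $N/8$ points. The monodromy group therefore contains $A_N$. $\Box$
\medskip

\noindent{\bf Remark}\quad
Lemma 2.7(b) also exhibits explicit points of a dominant component. Consider a Harbater--Mumford tuple $(g_1,g_1^{-1},\dots,g_m,g_m^{-1})$, and suppose that $g_1,\dots,g_l$ generate $G$ and that $g_{l+1},\dots,g_m$ have total weight at least $W_0$. By (B3) the last $m-l$ pairs can be conjugated independently, so the subsequence $(g_{l+1},\dots,g_m)$ can be made dominant. The component of this tuple therefore contains almost all coverings with its lifting invariant.

\section*{References}
\begin{description}
\item[{[BGS]}] J. Bourgain, A. Gamburd \& P. Sarnak, Markoff triples and strong approximation, C. R. Math. 354 (2016), 131--135.
\item[{[D]}] J. D. Dixon, The probability of generating the symmetric group, Math. Z. 110 (1969), 199--205.
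\item[{[DM]}] J. D. Dixon \& B. Mortimer, Permutation Groups, Springer, 1996.
\item[{[DT]}] N. Dunfield \& W. Thurston, Finite covers of random 3-manifolds, Invent. Math. 166 (2006), 457--521.
\item[{[F]}] M. Fried, Alternating groups and moduli space lifting invariants, Israel J. Math. 179 (2010), 57--125.
\item[{[FM]}] B. Farb \& D. Margalit, A Primer on Mapping Class Groups, Princeton, 2012.
\item[{[FV]}] M. Fried \& H. V\"olklein, The inverse Galois problem and rational points on moduli spaces, Math. Ann. 290 (1991), 771--800.
\item[{[GHS]}] T. Graber, J. Harris \& J. Starr, A note on Hurwitz schemes of covers of a positive genus curve, arXiv:math/0205056.
\item[{[Gi]}] R. Gilman, Finite quotients of the automorphism group of a free group, Canad. J. Math. 29 (1977), 541--551.
\item[{[Go]}] W. Goldman, Ergodic theory on moduli spaces, Ann. of Math. 146 (1997), 475--507.
\item[{[H]}] A. Hurwitz, Ueber Riemann'sche Fl\"achen mit gegebenen Verzweigungspunkten, Math. Ann. 39 (1891), 1--60.
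\item[{[HH]}] P. Hoffman \& J. Humphreys, Projective Representations of the Symmetric Groups, Oxford, 1992.
\item[{[Ka]}] V. Kanev, Irreducibility of Hurwitz spaces, arXiv:math/0509154.
\item[{[Ku]}] Vik. S. Kulikov, Factorization semigroups and irreducible components of Hurwitz space II, arXiv:1011.3619.
\item[{[LS]}] M. Liebeck \& A. Shalev, Fuchsian groups, coverings of Riemann surfaces, subgroup growth, random quotients and random walks, J. Algebra 276 (2004), 552--601.
\item[{[LZZ]}] A.-M. Li, G. Zhao \& Q. Zheng, The number of ramified covering of a Riemann surface by Riemann surface, Comm. Math. Phys. 213 (2000), 685--696.
\item[{[MS]}] T. M\"uller \& J.-C. Schlage-Puchta, Character theory of symmetric groups, subgroup growth of Fuchsian groups, and random walks, Adv. Math. 213 (2007), 919--982.
\item[{[RV]}] D. Roberts \& A. Venkatesh, Hurwitz monodromy and full number fields, Algebra Number Theory 9 (2015), 511--545.
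\item[{[Wa]}] B. Wajnryb, Orbits of Hurwitz action for coverings of a sphere with two special fibers, Indag. Math. 7 (1996), 549--558.
\item[{[Wo]}] M. M. Wood, An algebraic lifting invariant of Ellenberg, Venkatesh, and Westerland, Res. Math. Sci. 8 (2021), no.~21.
\end{description}
\end{document}
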